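\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\Fm}{\mathfrak{m}}
\newcommand{\FF}{\mathfrak{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\RU}{\mathrm{U}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\Iw}{\mathrm{Iw}}

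\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\title{On the First Fourier--Jacobi Coefficient and the Central Spinor $L$-value: Siegel Eigenforms of Degree Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a cuspidal Hecke eigenform of even weight for $\Sp_4(\Z)$ which is not a Saito--Kurokawa lift. We prove that the spinor $L$-function of $F$, and its twist by the character of conductor $3$, do not vanish at the center. It follows that every cuspidal eigenform of even weight has a nonzero Fourier coefficient at $x^2+xy+y^2$. In particular, its first Fourier--Jacobi coefficient is nonzero.
\end{abstract}

\section{Introduction}

Let $F$ be a cuspidal Hecke eigenform of weight $k$ for $\Sp_4(\Z)$, with Fourier and Fourier--Jacobi expansions
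$$
F(Z)=\sum_{S>0}a(F,S)e^{2\pi i\,\mathrm{tr}(SZ)}=\sum_{m\geq1}\phi_m(\tau,z)e^{2\pi i m\tau'},\qquad Z=\begin{pmatrix}\tau&z\\ z&\tau'\end{pmatrix}.
$$
We write $L(s,F)$ for the spinor $L$-function, normalized to have center $\frac12$. The sign of its functional equation is $(-1)^k$.

The first coefficient of an elliptic eigenform is nonzero because of the Hecke relations. In degree two these relations do not connect different fundamental discriminants, and the analogous statement is not formal. The problem goes back to Kohnen and Skoruppa (\cite{KS}), whose Rankin convolution represents the spinor $L$-function multiplied by a Petersson product with $\phi_1$. For odd $k$ one always has $\phi_1=0$. For even $k$, the computations of \cite{Sk} support the following.

\begin{conj}\label{conj}
If $k$ is even, then $\phi_1\neq0$.
\end{conj}

A proof was claimed in \cite{Ma}, but according to \cite[Remark 3.13]{PPSS} the argument appears to contain a gap. It is known that $F$ has infinitely many nonzero coefficients of fundamental discriminant (\cite{Sa}), but this says nothing about any given one. By B\"ocherer's conjecture, proved by Furusawa and Morimoto (\cite{FM}), the problem is tied to the central value $L(\frac12,F)$. The method of moments shows that this value is nonzero for many eigenforms of each large even weight (\cite{KST}, \cite{Bl}, \cite{BD}). It does not reach an individual form. For elliptic eigenforms of level one, the non-vanishing of every central value of sign $+1$ was recently proved by Jin (\cite{Jin}), by means of forms of half-integral weight modulo $2$.

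Let $\omega$ be the quadratic character of conductor $3$. Our main result is the following.

\begin{thm}\label{th-L}
If $k$ is even and $F$ is not a Saito--Kurokawa lift, then
$$
L(\tfrac12,F)\neq0\qquad\text{and}\qquad L(\tfrac12,F\otimes\omega)\neq0.
$$
\end{thm}

It has the following consequence for Fourier coefficients.

\begin{thm}\label{th-FJ}
Let $S_0=\left(\begin{smallmatrix}1&1/2\\1/2&1\end{smallmatrix}\right)$. Every cuspidal Hecke eigenform $F$ of even weight for $\Sp_4(\Z)$ satisfies $a(F,S_0)\neq0$. In particular, Conjecture \ref{conj} is true.
\end{thm}

The proof is $3$-adic. Let $K=\Q(\sqrt{-3})$, and let $V$ be the self-dual $3$-adic Galois representation of dimension four attached to $F$. Theorem \ref{th-L} is the combination of two statements about Bloch--Kato Selmer groups. In both, $k$ is arbitrary and $F$ is not a Saito--Kurokawa lift.

\begin{thm}\label{th-sel}
Each of $H^1_f(\Q,V)$ and $H^1_f(\Q,V\otimes\omega)$ has dimension $0$ if $k$ is even, and dimension $1$ if $k$ is odd.
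\end{thm}

\begin{thm}\label{th-conv}
If $L(\frac12,F)L(\frac12,F\otimes\omega)=0$, then $H^1_f(K,V)\neq0$.
\end{thm}

We now describe the proofs, following the order of the sections. Section \ref{sec-pre} recalls the objects attached to $F$. In Section \ref{sec-bound} we show that $V$ has a lattice on which $G_K$ acts trivially modulo $3$, which is an analogue of Hatada's congruences (\cite{Ha}). The reason is that genus two curves with a level three structure are parametrized by a hyperplane complement. Tate's estimates (\cite{Ta}) then produce a global class which is not Hodge--Tate, so that the two Selmer groups have dimension at most one. This step uses the Hodge--Tate weight $0$ of $V$, and hence the fact that $F$ is scalar valued.

Section \ref{sec-par} determines the parity of these dimensions. We compare congruent representations, as in the work of Mazur--Rubin (\cite{MR}) and Nekov\'a\v{r} (\cite{Ne}). The local comparison at $p$ is treated in rank two in \cite{BKNO}. We prove the case of rank four that we need, using the basis that underlies Nakamura's $\varepsilon$-isomorphism for trianguline modules (\cite{Na}).

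Theorem \ref{th-conv} is proved in Sections \ref{sec-theta} and \ref{sec-nv}. The method of deforming a reducible Galois representation is due to Ribet (\cite{Ri}), Skinner--Urban (\cite{SU}) and Bella\"iche--Chenevier (\cite{BC09}). The results of \cite{SU} exclude the two middle Hodge--Tate weights, which do occur in $V$; for elliptic curves this difficulty is addressed in \cite{Ur}. We start from a theta lift from the definite group $\RU_4$ to $\RU_{3,3}$. It is holomorphic, and it is cuspidal when the central value vanishes. It is not cohomological, but Coleman's method (\cite{Col}) deforms it all the same. A theta lift with two extra characters in its parameter also appears in the recent work on elliptic curves described in \cite{Notes}.

Section \ref{sec-theta} uses the endoscopic classification for unitary groups (\cite{Mok}, \cite{KMSW}). We refer to \cite{AGIKMS} and \cite{HD} for the results that were assumed in \cite{Mok}. The paper \cite{Jin} is used only for the assertion $a(F,S_0)\neq0$ when $F$ is a Saito--Kurokawa lift.

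\section{Galois Representations and Fourier Coefficients}\label{sec-pre}

\subsection{Notation}
Put $\varpi=\sqrt{-3}$ and $L=\Q_3(\varpi)$. Let $v$ be the valuation of $\C_3$ with $v(3)=1$. Fix an isomorphism $\C\cong\overline{\Q}_3$. The coefficient field $E$ is a finite extension of $\Q_3$, which we enlarge when necessary. Its ring of integers is $\CO$, with maximal ideal $\Fm$, and a bar over a lattice denotes reduction modulo $\Fm$. We write $G_{\Q,3}$ and $G_{K,3}$ for the Galois groups of the maximal extensions unramified outside $3$ and $\infty$.

Uniformizers correspond to geometric Frobenius elements. The cyclotomic character $\epsilon$ has Hodge--Tate weight $1$, and $\varphi$ acts on $D_\cris(\epsilon)$ by $3^{-1}$. The groups $H^1_f$ are those of \cite{BK}. One has $H^1_f(K,\Q_3(1))=\CO_K^\times\otimes\Q_3=0$.

\subsection{The representations attached to $F$}\label{ssec-V}
Until Section \ref{ssec-end}, we assume that $F$ is not a Saito--Kurokawa lift. By \cite{PSS}, $L(s,F)=L(s,\Pi)$ for a cuspidal representation $\Pi$ of $\GL_4(\A)$ of symplectic type. It is unramified at every prime, and it is tempered (\cite{We09}). Since $\Pi$ is unramified at $3$, it is not isomorphic to $\Pi\otimes\omega$. Hence its base change $\Pi_K$ is cuspidal and conjugate symplectic, and
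$$
L(s,\Pi_K)=L(s,F)L(s,F\otimes\omega).
$$

There is a semisimple representation $V$ of $G_{\Q,3}$ on $E^4$ with the following properties (\cite{We05}, \cite{BC11}, \cite{CH}, \cite{Ca}, \cite{Pe}).
\begin{enumerate}
\item $V$ has a non-degenerate equivariant alternating form with values in $E(1)$.
\item For $\ell\neq3$, the Frobenius eigenvalues at $\ell$ are the Satake parameters of $\Pi_\ell$ multiplied by $\ell^{-1/2}$.
\item $V$ is crystalline at $3$, with Hodge--Tate weights $k-1,\,1,\,0,\,2-k$. The eigenvalues of $\varphi$ have complex absolute value $3^{-1/2}$.
\item Let $\mathbb{L}$ be the $(2k-6)$-th tensor power of the $3$-adic Tate module on the stack $\CA_2$ of principally polarized abelian surfaces. Up to a Tate twist, every irreducible summand of $V$ is a subquotient of $H^3(\CA_{2,\overline{\Q}},\mathbb{L})\otimes E$.
\end{enumerate}
We have
\begin{equation}\label{eq-split}
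H^1_f(K,V)=H^1_f(\Q,V)\oplus H^1_f(\Q,V\otimes\omega).
\end{equation}
We shall also use the representation $V_{12}$ attached to the elliptic cusp form of level one and weight $12$, twisted so that its determinant is $\epsilon$. It is crystalline at $3$, and its $\varphi$-eigenvalues also have absolute value $3^{-1/2}$.

\subsection{B\"ocherer's formula}
The form $S_0$ represents the only class of discriminant $-3$. Therefore the main formula of \cite{FM} has the following special case.

\begin{thm}[Furusawa--Morimoto]\label{th-FM}
If $k$ is even, then $|a(F,S_0)|^2$ is a nonzero multiple of $L(\frac12,F)L(\frac12,F\otimes\omega)$.
\end{thm}

\section{An Upper Bound for the Selmer Groups}\label{sec-bound}

\subsection{Small representations}
We call a $3$-adic representation of $G_K$ {\sl small} if it has a stable $\Z_3$-lattice $T$ such that $G_K$ acts trivially on $T/3T$. This property is preserved by subquotients, direct sums, Tate twists and extension of scalars.

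\begin{prop}\label{prop-small}
The restrictions of $V$ and $V_{12}$ to $G_K$ are small.
\end{prop}

\begin{proof}
Let $Y$ be the complement of finitely many $K$-rational hyperplanes in an affine space. Let $\mathbb{M}$ be a torsion free lisse $\Z_3$-sheaf on $Y$ such that $\mathbb{M}/3$ is constant. By Brieskorn's theorem, the ring $H^*(Y_{\overline K},\F_3)$ is generated by the Kummer classes of the equations of the hyperplanes. As $\mu_3\subset K$, the group $G_K$ acts trivially on it. The injection
$$
H^i(Y_{\overline K},\mathbb{M})/3\hookrightarrow H^i(Y_{\overline K},\F_3)\otimes\mathbb{M}/3
$$
shows that $H^i(Y_{\overline K},\mathbb{M})\otimes\Q_3$ is small. This applies to the base $Y(3)=\mathbf{A}^1\setminus\mu_3$ of the Hesse family, on which the $3$-torsion is constant. Hence $V_{12}$ is small.

The complement of $\CM_2$ in $\CA_2$ is the smooth divisor of products of elliptic curves, which has $Y(3)\times Y(3)$ as a finite \'etale cover. So the rational cohomology of $\mathbb{L}$ on this divisor is small. By the Gysin sequence and the semisimplicity of $V$, it remains to show that $H^3(\CM_{2,\overline K},\mathbb{L})\otimes\Q_3$ is small.

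Let $B$ be the space of curves $y^2=x^5+ax^3+bx^2+cx+d$ with nonzero discriminant, and let $J$ be the Jacobian over $B$. Its geometric monodromy group on $J[3]$ is $\Sp_4(\F_3)$. The Shephard--Todd group $G_{32}\subset\GL_4(K)$ is generated by reflections of order $3$. It has basic invariants $a,b,c,d$ with rational coefficients, which make the complement $Y$ of its reflecting hyperplanes a Galois cover of $B$ (\cite{OS}, \cite[Section 3]{CCR}).

The geometric fundamental group of $Y$ is generated by meridians. Each of them maps to the cube of a meridian of the discriminant. So it acts on $J[3]$ by the cube of a transvection, that is, trivially. Now $\pi_1(Y_K)$ and $\pi_1(B_{\overline K})$ are normal in $\pi_1(B_K)$, and their intersection is $\pi_1(Y_{\overline K})$. Hence the action of $\pi_1(Y_K)$ on $J[3]$ commutes with $\Sp_4(\F_3)$, and is through $\pm1$. Since $2k-6$ is even, $\mathbb{L}/3$ is constant on $Y$.

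Finally, the subvariety of $Y$ on which the discriminant equals $1$ is finite, \'etale and surjective over $\CM_2$. Therefore the rational cohomology of $\mathbb{L}$ on $\CM_2$ injects into that on $Y$, which is small.
\end{proof}

\subsection{Global classes which are not Hodge--Tate}
Let $\FF$ be the maximal pro-$3$ quotient of $G_{K,3}$. Since $3$ is a regular prime, $\FF$ is a free pro-$3$ group of rank two (\cite[Chapter X]{NSW}). Let $W$ be a small representation of $G_{K,3}$. It factors through $\FF$, and $H^1(G_{K,3},W)=H^1(\FF,W)$. The Euler characteristics of $W$ for $\FF$ and for $G_{K,3}$ are both $-\dim W$. It follows that
\begin{equation}\label{eq-H2}
H^2(G_{K,3},W)=0.
\end{equation}

\begin{prop}\label{prop-sen}
Let $W$ be a small representation of $G_{K,3}$ whose restriction to $G_L$ is Hodge--Tate. Then the map
$$
H^1(G_{K,3},W)\longrightarrow H^1(L,W\otimes_{\Q_3}\C_3)
$$
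is surjective.
\end{prop}

\begin{proof}
Class field theory gives an isomorphism $\xi:\FF^{\rm ab}\to1+3\CO_L$ with $\xi\overline\xi=\epsilon$. Write
$$
\log\xi=3u+3\varpi w,\qquad u,w\in\Hom(\FF,\Z_3).
$$
Then $u,w$ is a basis of $\Hom(\FF,\Z_3)$, and $\log\epsilon=6u$. By \cite{Ta} there is an isomorphism $\iota:H^1(L,\C_3)\to L$ with $\iota(u)=1$. One of $\xi,\overline\xi$ has Hodge--Tate weight zero, so its logarithm is a coboundary. Hence
\begin{equation}\label{eq-w}
\iota(w)=\pm\varpi^{-1}.
\end{equation}

Let $H\subset G_L$ be the kernel of $u$, and choose $\gamma\in G_L$ with $u(\gamma)=1$. The field $\widehat L_\infty=\C_3^H$ is the completion of $\Q_3(\mu_{3^\infty})$. Let $R:\widehat L_\infty\to L$ be the normalized trace. We use three facts.
\begin{itemize}
\item[(a)] If a continuous cocycle $H\to\C_3$ has values of valuation $\geq s$, it is the coboundary of an element of valuation $\geq s-\frac14$.
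\item[(b)] $R$ preserves integrality, and $\iota(c)=R(c(\gamma))$ for every cocycle $c$ which vanishes on $H$.
\item[(c)] $v(z-Rz)\geq v(\gamma z-z)-\frac12$ for all $z\in\widehat L_\infty$.
\end{itemize}
Fact (a), with any positive number in place of $\frac14$, and the formula in (b) are in \cite[Section 3]{Ta}. For the rest, the ring of integers of $\widehat L_\infty$ is the completed direct sum of $\CO_L$ and of the $\CO_L$-modules $X_n$, $n\geq2$, spanned by the roots of unity of order $3^n$. The map $R$ is the projection to $\CO_L$. On $X_n$ the operator $\gamma^{3^{n-2}}-1$ is diagonal, with entries of valuation $\frac12$, and it is an integral multiple of $\gamma-1$. This gives (c).

Since $W$ is Hodge--Tate, every $\Q_3$-linear form on $H^1(L,W\otimes\C_3)$ has the shape $c\mapsto\mathrm{tr}_{L/\Q_3}\,\iota(\lambda\circ c)$ with $\lambda\in\Hom_{G_L}(W,\C_3)$. So it suffices to prove that, for $\lambda\neq0$, the numbers $\iota(\lambda\circ c)$ with $c\in H^1(\FF,W)$ span $L$ over $\Q_3$.

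Let $T$ be a lattice with trivial action modulo $3$. Choose $e\in T$ such that $z=\lambda(e)$ has the smallest possible valuation, say $r$. Then $v(gz-z)\geq r+1$ for all $g\in G_L$. By (a) there is $z'\in\widehat L_\infty$ with $v(z-z')\geq r+\frac34$. By (c), $v(z'-Rz')\geq r+\frac14$. Thus $Rz'\in L$ has valuation $r$. After dividing $\lambda$ by $Rz'$, we have
$$
r=0,\qquad Rz'=1,\qquad v(z-z')\geq\tfrac34,\qquad v(z-1)\geq\tfrac14.
$$

As $\FF$ is free, there are cocycles $c_u,c_w:\FF\to T$ which agree with $ue$ and $we$ on a pair of free generators. Modulo $3T$ they are homomorphisms, so they are congruent to $ue$ and $we$ everywhere.

The cocycle $\lambda\circ c_w-w$ has values of valuation $\geq\frac14$. By (a) and (b) its image under $\iota$ is integral. By \eqref{eq-w}, $\iota(\lambda\circ c_w)$ has valuation $-\frac12$.

The cocycle $\lambda\circ c_u$ has values of valuation $\geq1$ on $H$. By (a) it is cohomologous to a cocycle which vanishes on $H$ and whose value $z''$ at $\gamma$ satisfies $v(z''-z')\geq\frac34$. By (b),
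$$
\iota(\lambda\circ c_u)=Rz''\equiv Rz'=1\pmod\varpi.
$$
Two elements of $L$ of valuations $-\frac12$ and $0$ are linearly independent over $\Q_3$.
\end{proof}

\begin{cor}\label{cor-bound}
Let $W$ be $V$ or $V\otimes\omega$. Then $\dim_EH^1_f(\Q,W)\leq1$.
\end{cor}

\begin{proof}
The group $H^0(G_{\Q,3},W)$ vanishes by purity, and $H^2(G_{\Q,3},W)$ vanishes by \eqref{eq-H2}. Complex conjugation has trace zero on $W$, so $H^1(G_{\Q,3},W)$ has dimension two. Apply Proposition \ref{prop-sen} to $V$ and take eigenspaces of $\Gal(K/\Q)$. We find that $H^1(G_{\Q,3},W)$ surjects onto $H^1(\Q_3,W\otimes_{\Q_3}\C_3)$. The latter space has dimension one over $E$, because $0$ is a simple Hodge--Tate weight of $W$. A class in $H^1_f$ defines a Hodge--Tate extension, so it lies in the kernel.
\end{proof}

\section{The Parity of the Selmer Groups}\label{sec-par}

\subsection{Trianguline modules}
Write $\Gamma=\Gal(\Q_3(\mu_{3^\infty})/\Q_3)=\Delta\times\Gamma_1$ with $\Delta=\{\pm1\}$. Let $p_\Delta$ be the projector onto $\Delta$-invariants. Fix a generator $\gamma$ of $\Gamma_1$, and put $X=\gamma-1$ and $\Lambda=\CO[[X]]$. Let $\CH$ be the ring of analytic functions on $|X|<1$, so that $\CH^\times=E^\times\Lambda^\times$. Let $\CR$ be the Robba ring over $E$ in the variable $\pi$. For a character $\delta:\Q_3^\times\to E^\times$, let $\CR(\delta)=\CR e_\delta$ be the associated $(\varphi,\Gamma)$-module. We refer to \cite{Cz} and \cite{KPX} for this theory.

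We call $\delta$ {\sl generic} if $\delta(3)\notin3^\Z$. In that case $\psi-1$ is surjective on $\CR(\delta)$. Moreover, $1-\varphi$ maps $\CR(\delta)^{\psi=1}$ bijectively onto the free $\CH[\Delta]$-module generated by $(1+\pi)e_\delta$ (see \cite[Section 2]{Ch}). Define $g_\delta\in\CR(\delta)^{\psi=1}$ by
$$
(1-\varphi)g_\delta=p_\Delta\big((1+\pi)e_\delta\big).
$$

Let $D$ have a triangulation with graded pieces $\CR e_{\delta_i}$, $1\leq i\leq4$, where all $\delta_i$ are generic. Then $H^0(D)=H^2(D)=0$. The $\CH$-module $H(D)=(D^{\psi=1})^\Delta$ has a basis $g_1,\dots,g_4$ lifting the $g_{\delta_i}$, and $H(D)/X=H^1(D)$. We put
$$
g(D)=g_1\wedge\dots\wedge g_4.
$$
If $D=D_\rig(T[1/3])$, then $H(D)=H^1_\Iw(\Q_3,T)\otimes_\Lambda\CH$.

By a {\sl symplectic lattice} we mean a representation $T$ on $\CO^4$ with a perfect alternating pairing to $\CO(1)$. The pairing determines a basis of $\det T$, and hence a basis $\mathbf{e}$ of the determinant of each $(\varphi,\Gamma)$-module attached to $T$. Put $d(T)=\det^{-1}R\Gamma(\Q_3,T)$. This is a free $\CO$-module of rank one with reduction $d(\overline T)$.

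\begin{lem}\label{lem-det}
Let $T$ be a symplectic lattice for $G_{\Q_3}$. Suppose that $D=D_\rig(T[1/3])$ has a generic triangulation with $e_{\delta_1}\wedge\dots\wedge e_{\delta_4}=\mathbf{e}$. Then the image of $g(D)$ in $\det H^1(D)$ is a basis of $d(T)$. Its reduction in $d(\overline T)$ depends only on the symplectic representation $\overline T$.
\end{lem}

\begin{proof}
For a basis $b=(b_i)$ of $D$ and $n\geq1$, put
$$
b^{(n)}=\big(p_\Delta((1+\pi)\varphi^n(b_i))\big)_{1\leq i\leq4}.
$$
We recall how these elements describe $D^{\psi=0}$ (\cite[Section V.1]{Cz}, \cite[Section 3.1]{KPX}). This module is induced from the module $(1+\pi)\varphi^n(D)$ over $1+3^n\Z_3$. Let $\gamma_n\in\Gamma$ correspond to $1+3^n$. Under $x\mapsto(1+\pi)\varphi^n(x)$, the action of $Y=\gamma_n-1$ becomes the operator
$$
\pi+(1+\pi)(\gamma_n-1)
$$
on $D$. Fix $r<1$ close to $1$. On the circle $|\pi|=r$, the operator norm of $\gamma_n-1$ tends to $0$ as $n\to\infty$. Hence every Laurent series $f$ on this circle satisfies
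\begin{equation}\label{eq-pert}
\|f(Y)-f(\pi)\|\leq o(1)\,\|f\|,
\end{equation}
uniformly in $f$. So, for large $n$, the family $b^{(n)}$ is a basis of $(D^{\psi=0})^\Delta$ over the circle $|Y|=r$. This is the circle $|X|=r_n$, where $r_n=r^{1/3^{n-1}}$.

Let $b'=bA$ be a second basis, defined at the radius $r$, with $\det A=1$. By \eqref{eq-pert}, the matrix of $b'^{(n)}$ in the basis $b^{(n)}$ is $A(Y)+o(1)$. Therefore
\begin{equation}\label{eq-bases}
{\textstyle\bigwedge} b'^{(n)}=(1+o(1)){\textstyle\bigwedge} b^{(n)}\qquad\text{on }|X|=r_n.
\end{equation}

Take for $b$ a basis of the integral overconvergent module $D^\dagger(T)$ with $\bigwedge b=\mathbf{e}$. For this basis the estimate holds on all circles $r\leq|\pi|<1$ at once, by the maximum principle. Thus $b^{(n)}$ is a basis over the whole annulus $r_n\leq|X|<1$. It is also a basis of $(D(T)^{\psi=0})^\Delta$ over the $\Fm$-adic completion $\widehat\Lambda$ of $\Lambda[1/X]$, where $D(T)$ is Fontaine's module. The map $1-\varphi$, from the part $\psi=1$ to the part $\psi=0$, becomes an isomorphism over $\widehat\Lambda$, and over the annulus when $n$ is large (\cite[Section V.1]{Cz}).

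Let $g$ be a $\Lambda$-basis of $\det^{-1}R\Gamma_\Iw(\Q_3,T)$. We obtain
\begin{equation}\label{eq-f}
(1-\varphi)g=f\cdot{\textstyle\bigwedge} b^{(n)},
\end{equation}
where $f\in\widehat\Lambda^\times$ converges and is invertible on $r_n\leq|X|<1$. Such a series has the same dominant monomial $cX^m$ on all circles of the annulus. Letting the radius tend to $1$, we see that $c\in\CO^\times$ and that $\overline cX^m$ is the lowest term of $\overline f$.

Take for $b'$ a basis adapted to the triangulation and lifting the $e_{\delta_i}$. We may assume that $r$ was chosen after $b$ and $b'$. Since $\prod\delta_i(3)=1$, we have $(1-\varphi)g(D)=\bigwedge b'^{(n)}$. Write $g(D)=hg$ with $h\in\CH^\times$. By \eqref{eq-bases} and \eqref{eq-f}, we have $|hf-1|<1$ on $|X|=r_n$ for large $n$. The dominant monomial of $h$ is $h(0)$. Hence $m=0$ and $h(0)c\equiv1\pmod\Fm$.

So $h\in\Lambda^\times$, and the image of $g(D)$ in $d(\overline T)$ is that of $\overline f(0)^{-1}\overline g$. By the reduction of \eqref{eq-f}, this element is determined by $\overline T$, $\overline b$ and $n$. For two lattices with the same reduction we can use the same $\overline b$ and the same $n$.
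\end{proof}

For generic $\delta$, let $s(\delta)\in E$ be the Tate pairing of the classes of $g_\delta$ and $g_{\epsilon\delta^{-1}}$.

\begin{lem}\label{lem-s}
One has $s(\delta)\in\CO$, and $\delta(-1)s(\delta)$ modulo $\Fm$ is independent of $\delta$.
\end{lem}

\begin{proof}
In Herr's complex, an element $x$ with $\psi x=x$ gives the cocycle $(x,x')$, where $x'=(\gamma-1)^{-1}(\varphi-1)x$ and $\psi x'=0$. Up to a fixed unit, the pairing of $(x,x')$ with $(y,y')$ is $\{x',\varphi y\}-\{x,\gamma y'\}$. Here $\{\,,\}$ is the residue pairing, for which $\varphi$ and $\psi$ are adjoint. Hence the first term vanishes, and the pairing equals
$$
\big\{(1-\varphi)x,\ \gamma(\gamma-1)^{-1}(1-\varphi)y\big\}.
$$
For $x=g_\delta$ and $y=g_{\epsilon\delta^{-1}}$, this expression involves only the restriction of $\delta$ to $\Z_3^\times$. The operator $\gamma-1$ is invertible on the part $\psi=0$ of an integral \'etale $(\varphi,\Gamma)$-module. So $s(\delta)$ is integral, and its reduction depends only on the reduction of $\delta|_{\Z_3^\times}$, that is, on $\delta(-1)$. Finally, the cup product in degree one is anticommutative. Thus $s(\epsilon\delta^{-1})=-s(\delta)$, while $(\epsilon\delta^{-1})(-1)=-\delta(-1)$.
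\end{proof}

\subsection{Proof of Theorem \ref{th-sel}}
In view of Corollary \ref{cor-bound}, it is enough to prove the following.

\begin{prop}
Let $W$ be $V$ or $V\otimes\omega$. Then $\dim_EH^1_f(\Q,W)\equiv k\pmod2$.
\end{prop}

\begin{proof}
For the moment we also allow $W$ to be the orthogonal sum $V_{12}\oplus V_{12}$.

By Proposition \ref{prop-small}, $W$ has a $G_\Q$-stable $\CO$-lattice $T_0$ on which $G_K$ acts trivially modulo $3$. The dual lattice $T_0^\vee\subset W$ has the same property. After a ramified quadratic extension of $E$, the midpoint
$$
T=\sum_{a\in E^\times}\big(aT_0\cap a^{-1}T_0^\vee\big)
$$
is self-dual, and $G_K$ acts trivially on $T/3T$. So $\overline T$ is the sum of two Lagrangian planes, on which $G_\Q$ acts by $1$ and by $\omega$. In particular, the symplectic representation $\overline T$ is the same in the three cases.

The space $H^1(\Q_3,W)$ has dimension four and carries a non-degenerate symmetric form. For a Lagrangian plane $\CL$ with basis $l_1,l_2$, choose $l_i^*$ with $\langle l_i,l_j^*\rangle=\delta_{ij}$, and put $g_\CL=l_1\wedge l_2\wedge l_2^*\wedge l_1^*$. This element depends only on $\CL$, and
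\begin{equation}\label{eq-lag}
g_\CL=(-1)^{\dim(\CL\cap\CL')}g_{\CL'}.
\end{equation}
We shall compare three Lagrangian planes.

By \eqref{eq-H2} and Poitou--Tate duality, $H^1(G_{\Q,3},W)$ maps isomorphically onto a Lagrangian plane $\CL_0$. The Poitou--Tate triangle
$$
R\Gamma(G_{\Q,3},T)\to R\Gamma(\Q_3,T)\to R\Gamma(G_{\Q,3},T)^\vee[-2]
$$
gives a basis of $d(T)$, which is $g_{\CL_0}$ up to a universal sign. The triangle commutes with reduction. Hence the image of $g_{\CL_0}$ in $d(\overline T)$ is the same in the three cases.

A self-dual $\varphi$-stable complete flag in $D_\cris(V)$ gives a triangulation of $D=D_\rig(W)$ for $W=V$, and by twisting for $W=V\otimes\omega$. Let $D^+$ be its step of rank two. For $W=V_{12}\oplus V_{12}$ we proceed in the same way, and arrange that $D^+$ is the sum of two copies of one submodule of $D_\rig(V_{12})$. In all cases $\delta_i(3)$ has complex absolute value in $3^{\frac12+\Z}$, so the triangulation is generic. We have $\delta_4=\epsilon\delta_1^{-1}$ and $\delta_3=\epsilon\delta_2^{-1}$, and we choose the $e_{\delta_i}$ to form a symplectic basis of the graded module. Then $\CL^+=H^1(D^+)$ is Lagrangian, and
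$$
g(D)=s(\delta_1)s(\delta_2)\,g_{\CL^+}=s(\delta_1)s(\delta_2)(-1)^{\dim(\CL_0\cap\CL^+)}g_{\CL_0}
$$
in $\det H^1(D)$. By Lemma \ref{lem-det}, the scalar on the right is a unit whose reduction is the same in the three cases. By Lemma \ref{lem-s}, the sign
\begin{equation}\label{eq-sign}
(\delta_1\delta_2)(-1)\cdot(-1)^{\dim(\CL_0\cap\CL^+)}
\end{equation}
is then the same in the three cases. For $V_{12}\oplus V_{12}$ both factors are $+1$. So \eqref{eq-sign} always equals $+1$.

Now let $W$ be $V$ or $V\otimes\omega$. One Hodge--Tate weight of $D^+$ belongs to $\{k-1,2-k\}$, and the other to $\{1,0\}$. Let $\nu$ be the number of these two weights which are not positive. Then $(\delta_1\delta_2)(-1)=(-1)^{k+\nu}$, and hence $\dim(\CL_0\cap\CL^+)\equiv k+\nu\pmod 2$.

The third Lagrangian plane is $\CL_f=H^1_f(\Q_3,W)$. By genericity, it is the kernel of $H^1(D)\to H^1(D[1/t])$, where $t=\log(1+\pi)$. For the same reason, $H^1(D^+[1/t])$ injects into $H^1(D[1/t])$. Thus $\CL_f\cap\CL^+=H^1_f(D^+)$. The dimension of this space is that of $D_{\rm dR}(D^+)/\mathrm{Fil}^0$ (\cite[Section 1.4]{Be}), namely $2-\nu$. Since $H^1_f(\Q,W)=\CL_0\cap\CL_f$, formula \eqref{eq-lag} gives
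$$
\dim H^1_f(\Q,W)\equiv(k+\nu)+(2-\nu)\equiv k\pmod2.\qedhere
$$
\end{proof}

\section{A Cuspidal Theta Lift: the Pair $\RU_4\times\RU_{3,3}$}\label{sec-theta}

In this section, and in Sections \ref{ssec-fam} and \ref{ssec-conv}, we assume that
\begin{equation}\label{eq-zero}
L(\tfrac12,\Pi_K)=0.
\end{equation}

\subsection{The theta lift}
Let $\RU_4$ be the unitary group of the standard positive definite Hermitian form on $K^4$. It is quasi-split at every prime. Let
$$
G=\RU_{3,3}=\{g\in\GL_6(K):g^*Jg=J\},\qquad J=\begin{pmatrix}0&1_3\\-1_3&0\end{pmatrix}.
$$
Let $B\subset G$ be the Borel subgroup of block upper triangular matrices whose upper left block is upper triangular. Its torus over $\Q_3$ is $(L^\times)^3$. Parabolic induction and Jacquet modules are normalized.

\begin{prop}\label{prop-theta}
There is an irreducible cuspidal representation $\sigma$ of $G(\A)$ with the following properties.
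\begin{enumerate}
\item $\sigma_\infty$ is a holomorphic lowest weight module, whose lowest $K$-type has highest weight $(k-1,2,2;-2,-2,1-k)$.
\item For $\ell\neq3$, $\sigma_\ell$ has a nonzero $G(\Z_\ell)$-fixed vector. If $\ell$ splits in $K$, its Satake parameters are those of $\Pi_\ell$ together with $\ell^{\pm1/2}$.
\item $\sigma_3$ embeds in $\mathrm{Ind}_B^G(|\cdot|_L^{-1/2}\otimes\mu_1\otimes\mu_2)$, where $\mu_1,\mu_2$ are unitary and unramified.
\end{enumerate}
\end{prop}

\begin{proof}
The representation $\Pi_K$ is a simple generic parameter for $\RU_4$, with regular infinitesimal character. By \cite{Mok} and \cite{KMSW}, every member of its global packet is automorphic. Choose a member $\sigma^0$ which is spherical for the stabilizer of $\CO_K^4$ at all $\ell\neq3$. The highest weight of $\sigma^0_\infty$ is $(k-3,0,0,3-k)$. Let $\Theta_r$ be the global theta lift of $\sigma^0$ to $\RU_{r,r}$, formed with trivial splitting characters.

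The lift $\Theta_0$ vanishes because $\sigma^0$ is not trivial. By the Rallis inner product formula (\cite{Ya}), a first occurrence at $r=1$ would give a pole of $L(s,\Pi_K)$ at $s=\frac32$, and a first occurrence at $r=2$ would give $L(\frac12,\Pi_K)\neq0$. So $\Theta_1=\Theta_2=0$, and $\Theta_3$ is cuspidal by the tower property.

We turn to the local lifts. At infinity, the lift to $\RU_{3,3}$ is nonzero and satisfies (1) for the appropriate sign of the additive character (\cite{KV}). At $\ell\neq3$ we have the unramified correspondence. At $3$ the parameter is a sum of unitary unramified characters of $L^\times$. None of them is conjugate symplectic, since $L/\Q_3$ is ramified. So the packet consists of a single unitary principal series of the quasi-split group. The equal rank lift exists for exactly one of the two spaces of dimension four, and it preserves the parameter. Therefore the lift $\sigma'$ of $\sigma^0_3$ to $\RU_{2,2}(\Q_3)$ is nonzero. The lift to $\RU_{3,3}(\Q_3)$ is then the Langlands quotient of $|\cdot|_L^{1/2}\rtimes\sigma'$ (\cite[Section 4]{AG}). It embeds in $|\cdot|_L^{-1/2}\rtimes\sigma'$, which gives (3).

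By \cite[Theorem 1.3 and Section 11]{GQT}, the Petersson product on $\Theta_3$ is a nonzero multiple of $L(\frac32,\Pi_K)$ times a product of normalized local zeta integrals. The value $L(\frac32,\Pi_K)$ is nonzero. At $\ell\neq3$ we use unramified data, for which the local integral is nonzero. At $3$ the integral is not identically zero, because the local lift is nonzero. At infinity the group is compact, and the integral is that of a matrix coefficient of the Weil representation against one of $\sigma^0_\infty$. It is not identically zero by Schur orthogonality. Hence $\sigma=\Theta_3$ is nonzero and satisfies (2). It is irreducible by Howe duality.
\end{proof}

\subsection{Hermitian modular forms}\label{ssec-herm}
Let $I\subset G(\Z_3)$ be the subgroup of matrices which lie in $B$ modulo $3$. Put $\mathcal{K}=I\times\prod_{\ell\neq3}G(\Z_\ell)$. Since $K$ has class number one, strong approximation gives $G(\A_f)=G(\Q)\mathcal{K}$.

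Let $\rho$ be the algebraic representation of $\GL_3\times\GL_3$ which corresponds to the lowest $K$-type of $\sigma_\infty$. For an integer $t\geq0$, let $\CS_t$ be the space of holomorphic cusp forms on the Hermitian half-space of degree three, of level $G(\Q)\cap\mathcal{K}$ and weight $\rho\otimes(\det\boxtimes\det)^t$. A form has an expansion $f=\sum_Na(f,N)q^N$, indexed by positive Hermitian matrices. The space $\CS_t$ has a basis of forms whose coefficients lie in a number field and have bounded denominators (\cite{Sh}, \cite{Lan}).

We use the spherical Hecke operators at the split primes, which we call {\sl tame}. We also use the operators $[Id_iI]$ for $i=1,2,3$, where $d_i$ is the torus element $(\varpi,\dots,\varpi,1,\dots,1)$ with $i$ entries $\varpi$. All these operators commute, and they have coset representatives in the rational Siegel parabolic subgroup. So the operator $\mathsf{T}$ of each double coset acts by a finite sum
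\begin{equation}\label{eq-hecke}
a(\mathsf{T}f,N)=\sum_Ac(A,N)\,|\det A|^{-2t}\,\rho_A\,a(f,A^*NA).
\end{equation}
Here $A\in\GL_3(K)$, the $c(A,N)$ are integers independent of $t$, and $\rho_A$ is the value of $\rho$ on the automorphy factor. For a tame operator, $A\in\GL_3(\CO_L)$. For $[Id_iI]$ one has $|\det A|^2=3^i$. Hence
$$
U_i=3^{it}[Id_iI]
$$
is given by a formula which does not involve $t$. The operator $U_3$ is a nonzero constant multiple of the operator $U$ defined by $a(Uf,N)=a(f,3N)$.

By an {\sl eigenform} we mean a common eigenvector of all these operators whose $U_i$-eigenvalues are nonzero. By Casselman's theorem (see \cite[Section 6.4]{BC09}), the nonzero systems of eigenvalues of the $[Id_iI]$ on an admissible representation correspond to the unramified characters $\nu_1\otimes\nu_2\otimes\nu_3$ in its Jacquet module. The eigenvalue of $[Id_iI]$ is $\delta_B^{-1/2}(d_i)\,(\nu_1\cdots\nu_i)(\varpi)$. For an eigenform in $\CS_t$ we define $u_1,u_2,u_3$ by
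\begin{equation}\label{eq-u}
3^{-1/2}\nu_i(\varpi)=3^{-t}u_i.
\end{equation}
Thus $u_i$ is the eigenvalue of $U_i/U_{i-1}$, with $U_0=1$, multiplied by a constant independent of $t$.

By Proposition \ref{prop-theta} and Frobenius reciprocity, $\sigma$ contains an eigenform $f_0\in\CS_0$ with
\begin{equation}\label{eq-u0}
u_1=1,\qquad|u_2|_\C=|u_3|_\C=3^{-1/2}.
\end{equation}
We replace it by a form with the same eigenvalues and with algebraic coefficients.

\begin{lem}\label{lem-gal}
Let $t\geq1$, and let $f\in\CS_t$ be an eigenform. There is a semisimple representation $r_f:G_{K,3}\to\GL_6(\overline\Q_3)$ with the following properties.
\begin{enumerate}
\item At a prime above a split prime $\ell$, the Frobenius eigenvalues are the Satake parameters of $f$ multiplied by $\ell^{-1/2}$. Their complex absolute values are at least $\ell^{-3}$.
\item $r_f|_{G_L}$ is semistable, with $\varphi$-eigenvalues $3^{-t}u_i$ and $3^{t-1}u_i^{-1}$ for $i=1,2,3$.
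\item At each embedding of $L$, the Hodge--Tate weights are
$$
t+k-1,\quad t+1,\quad t,\qquad1-t,\quad-t,\quad2-k-t.
$$
\end{enumerate}
\end{lem}

\begin{proof}
Choose an irreducible cuspidal representation on which $f$ has nonzero projection. Its infinitesimal character consists of the numbers in (3) decreased by $\frac12$, and so it is regular. By \cite{Mok}, it has a parameter $\boxplus_j(\tau_j,b_j)$ with $\tau_j$ cuspidal and conjugate self-dual. Each $\tau_j$ is regular algebraic up to a twist. We let $r_f$ be the corresponding sum of twists of the representations of \cite{CH}. This gives (3) and the first assertion of (1). The second assertion holds because the Satake parameters of a unitary representation of $\GL_6(\Q_\ell)$ have absolute value at least $\ell^{-5/2}$.

All members of a local Arthur packet have the same infinitesimal parameter (\cite{Moe}). So the restriction to the Weil group of $L$ of the Langlands parameter attached to $\boxplus_j(\tau_j,b_j)$ has semisimplification $\bigoplus_i\nu_i^{\pm1}$. Now (2) follows from \eqref{eq-u} and local-global compatibility at $3$ (\cite{Ca}).
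\end{proof}

\section{Non-vanishing of the Central Value}\label{sec-nv}

\subsection{A family of cusp forms through $f_0$}\label{ssec-fam}
Since $3$ ramifies in $K$, we give the construction of the family. It needs no classicality theorem. By a {\sl series} we mean a formal sum $\sum_{N\geq0}a(N)q^N$. Let $\Fr$ be the substitution $q^N\mapsto q^{3N}$. For a scalar series $a$ and any series $f$,
\begin{equation}\label{eq-UV}
U(\Fr(a)f)=a\,U(f).
\end{equation}

Let $\CE$ be a Siegel modular form of degree six, level one and even weight $h$, with coefficients in $\Z_{(3)}$ and $\CE\equiv1\pmod3$. A lift of a suitable power of the Hasse invariant will do. Let $\CA$ be the ring of such Siegel forms, without the congruence condition, whose weight is divisible by $h$. It is finitely generated (\cite[Chapter V]{FC}). Let $x_1,\dots,x_m$ generate the part of weight zero of $\CA[1/\CE]$.

By the overconvergence of the canonical subgroup (\cite{AM}, \cite[Chapter III]{Sch}), the $\Fr(x_j)$ and $e=\Fr(\CE)/\CE$ are overconvergent functions on the ordinary locus. Thus they are given by overconvergent power series in $x_1,\dots,x_m$ over $\Z_3$, which we may choose in the form
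$$
\Phi_j\equiv x_j^3,\qquad\tilde e\equiv1\pmod3.
$$

The group $G(\Q)\cap\mathcal{K}$ preserves the lattice $\varpi^{-1}\CO_K^3\oplus\CO_K^3$, which is unimodular for the alternating trace form. This gives a linear modular embedding of the Hermitian half-space into the Siegel half-space of degree six. We restrict all the above series along it. The induced map of Baily--Borel compactifications is finite, because the ample Hodge bundle pulls back to an ample bundle. Hence $\bigoplus_{s\geq0}\CS_{hs}$ is a finitely generated module over $\CA\otimes\C$. Choose generators with algebraic coefficients, and divide each of them by the power of $\CE$ that brings its weight back to $\rho$. We get series $y_1,\dots,y_n$ with bounded coefficients in $\rho\otimes E$. From now on we regard $\CS_{hs}$ as a space over $E$.

For $R>1$ in $3^\Q$, let $\CT_R$ be the algebra of power series over $E$ in $x_1,\dots,x_m$ which converge on the closed polydisc of radius $R$. Let $M_R=\sum_l\CT_Ry_l$. This is a space of bounded series, and it is a Banach space as a quotient of $\CT_R^n$. It contains $\CE^{-s}\CS_{hs}$ for all $s\geq0$. The next argument is that of Dwork and Monsky (\cite{Mon}).

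\begin{lem}
If $R$ is close to $1$, then $U$ is a compact operator on $M_R$.
\end{lem}

\begin{proof}
For $R$ close to $1$, the series $\Phi_j-x_j^3$ and $\tilde e-1$ have norm less than $1$ in $\CT_R$. Then $x_j\mapsto\Phi_j$ defines a map $\Phi:\CT_{R^3}\to\CT_R$. By successive approximation, $\CT_R$ is free over $\Phi(\CT_{R^3})$ on the monomials $x^\alpha$ with $0\leq\alpha_j\leq2$. Choose $s$ such that $f_{\alpha,l}=\CE^sx^\alpha y_l$ lies in $\CS_{hs}$ for all these $\alpha$ and all $l$. Since $\tilde e$ is a unit, the $x^\alpha\tilde e^{-s}$ also form a basis. So every element of $M_R$ can be written as
$$
\sum_{\alpha,l}\Fr(a_{\alpha,l})\,\Fr(\CE)^{-s}f_{\alpha,l},\qquad a_{\alpha,l}\in\CT_{R^3},
$$
with the norms of the $a_{\alpha,l}$ bounded by a constant times its own norm. By \eqref{eq-UV}, its image under $U$ is $\sum a_{\alpha,l}\,\CE^{-s}U(f_{\alpha,l})$. Thus $U$ maps $M_R$ continuously to $M_{R^3}$. The inclusion $M_{R^3}\to M_R$ is compact.
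\end{proof}

\begin{prop}\label{prop-fam}
There are a closed disc $\DD$ around $0$ with coordinate $s$, a reduced affinoid $\mathcal{X}$ which is finite and flat over $\DD$, and a homomorphism from the Hecke algebra of Section \ref{ssec-herm} to $\CO(\mathcal{X})$, with the following properties.
\begin{enumerate}
\item The eigenvalues of $f_0$ are the values at a point above $s=0$.
\item For all but finitely many positive integers $s\in\DD$, the values at each point above $s$ are the eigenvalues of an eigenform in $\CS_{hs}$.
\item There is a continuous pseudocharacter $G_{K,3}\to\CO(\mathcal{X})$ which interpolates the traces of the $r_f$. At the point in (1) it is the trace of $V\oplus1\oplus\epsilon$.
\end{enumerate}
\end{prop}

\begin{proof}
For $s$ in a small disc $\DD$, the operators $U^{(s)}=U\circ e^{-s}$ form an analytic family of compact operators on $M_R$. By \eqref{eq-UV},
$$
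U(\CE^sf)=\CE^sU^{(s)}(f).
$$
Put $A=\CO(\DD)$. We apply the Riesz theory of \cite[Part A]{Col}. After shrinking $\DD$, we obtain a monic polynomial $Q\in A[Z]$ with invertible constant term and a decomposition $M_R\widehat\otimes A=\CN\oplus\CN'$ such that:
\begin{itemize}
\item $\CN$ is free of finite rank, and its fibre at $0$ contains $f_0$;
\item $Q(U^{(s)})$ is zero on $\CN$ and invertible on $\CN'$;
\item the projector $\mathrm{pr}$ onto $\CN$ is a limit of polynomials in $U^{(s)}$.
\end{itemize}
The fibre of $\CN$ at $0$ is a space of series. So, after shrinking $\DD$ again, some finite set of Fourier coefficients gives a system of coordinates on the free module $\CE^s\CN$.

Let $\CM$ be the $A$-module of series over $A$ whose value at every positive integer $s\in\DD$ lies in $\CS_{hs}$ and is killed by $Q_s(U)$. Such a value lies in the fibre of $\CE^s\CN$. Given an element of $\CM$, subtract from it the element of $\CE^s\CN$ with the same coordinates. The difference vanishes at infinitely many $s$, and so it is zero. Therefore $\CM\subset\CE^s\CN$. In particular $\CM$ is free of finite rank, and its fibre at $s$ injects into $\CS_{hs}$ for all but finitely many positive integers $s$.

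For a positive integer $s$, the series $f_0=\CE^{-s}(\CE^sf_0)$ lies in $\CE^{-s}\CS_{hs}$. This space is finite dimensional and stable under $U^{(s)}$, and hence under the projector. Therefore $\CE^s\mathrm{pr}(f_0)$ belongs to $\CM$. Its value at $0$ is $f_0$.

Formula \eqref{eq-hecke} with $t=hs$ makes the tame operators and the $U_i$ act on $\CM$. They generate a finite torsion free $A$-algebra, and we let $\mathcal{X}$ be its reduced spectrum. Specializing $\CE^s\mathrm{pr}(f_0)$ at $0$ gives (1). We shrink $\DD$ and keep the connected component of this point, so that the $U_i$ become invertible. Then (2) follows from the injectivity noted above.

By \eqref{eq-hecke}, the tame operators do not increase the supremum norm of the coefficients, so they are power bounded on $\mathcal{X}$. The points in (2) are Zariski dense, and the Frobenius elements above split primes are dense in $G_{K,3}$. The pseudocharacter now exists by Chenevier's argument (\cite[Section 7.5]{BC09}). Its value at the point in (1) is given by Proposition \ref{prop-theta}(2).
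\end{proof}

\subsection{Proof of Theorem \ref{th-conv}}\label{ssec-conv}
We assume \eqref{eq-zero} and $H^1_f(K,V)=0$, and we derive a contradiction.

Take a finite cover of a component of $\mathcal{X}$ through the point of $f_0$, and normalize it. We obtain a smooth connected affinoid curve $\mathcal{Y}$, finite over $\DD$, with a point $y$ above the point of $f_0$. We choose the cover so that, over its function field, the pseudocharacter is the trace of a sum $\bigoplus_jr_j$ of absolutely irreducible representations. Each $r_j$ has stable lattices over the local ring at $y$. Each such lattice extends to a continuous family over an affinoid neighbourhood of $y$, and all but finitely many fibres of this family are irreducible (see \cite[Section 7.8]{BC09}).

Choose points $y_n\to y$ which correspond to eigenforms $f_n\in\CS_{t_n}$, where the positive integers $t_n$ tend to infinity. We pass freely to subsequences. The $u_i$ are analytic functions on $\mathcal{Y}$, and their values at $y$ satisfy \eqref{eq-u0}.

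\begin{lem}\label{lem-period}
There is an index $j$ with the following properties.
\begin{enumerate}
\item For all $n$ in a subsequence, the fibre of $r_j$ at $y_n$ has a nonzero crystalline period over $L$ on which $\varphi$ acts by $\alpha_n=3^{-t_n}u_1(y_n)$.
\item For every stable lattice in $r_j$, the fibre $W$ at $y$ satisfies $D_\cris(W|_{G_L})^{\varphi=1}\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{lem-gal}(2), $\alpha_n$ is an eigenvalue of $\varphi$ on $D_{\rm st}(r_{f_n})$. By \eqref{eq-u0}, $\alpha_n/3$ is not an eigenvalue when $n$ is large. So the monodromy operator kills an eigenvector for $\alpha_n$, which is therefore crystalline. One of the $r_j$ contains such a vector for infinitely many $n$. This proves (1).

The eigenvector defines a saturated submodule of rank one in the $(\varphi,\Gamma)$-module over $L$ of this fibre. Its character is $\tau_1^{m_1}\tau_2^{m_2}\,\mathrm{unr}(\alpha_n)$. Here $\tau_1,\tau_2$ are the embeddings of $L$, the integer $m_i$ is a Hodge--Tate weight of $r_{f_n}$ at $\tau_i$, and $\mathrm{unr}(\alpha)$ is the unramified character with value $\alpha$ at $\varpi$ (\cite[Section 6.2]{KPX}). For large $n$ we have $v(\alpha_n)=-t_n$, and weak admissibility gives $m_1+m_2\geq2t_n$. By Lemma \ref{lem-gal}(3), it follows that $m_i=t_n+c_i$ with $c_i\in\{0,1,k-1\}$. We may assume that $c_1$ and $c_2$ do not depend on $n$. The character is then the value at $y_n$ of the analytic family
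$$
\delta=\epsilon^{hs}\,\tau_1^{c_1}\tau_2^{c_2}\,\mathrm{unr}(u_1).
$$

Extend the given lattice to a family $\mathcal{W}$ near $y$. By \cite[Section 4.4]{KPX}, the cohomology of $D_\rig(\mathcal{W})(\delta^{-1})$ is computed by a perfect complex which commutes with base change. So the set of points at which the fibre has nonzero $H^0$ is Zariski closed. It contains the $y_n$, and hence it contains $y$. At $y$ we have $\delta=\tau_1^{c_1}\tau_2^{c_2}$, which is crystalline with $\varphi=1$. This proves (2).
\end{proof}

Each irreducible constituent of a fibre $W$ of $r_j$ at $y$ is $1$, or $\epsilon$, or a summand of $V|_{G_K}$. Among these, only the trivial character has $1$ as an eigenvalue of $\varphi$. By Lemma \ref{lem-period}(2), the trivial character occurs in $W$. It occurs exactly once.

We now choose the lattice as in Ribet's lemma. If $W$ has a non-trivial irreducible quotient, we replace the lattice by the kernel of the map onto that quotient. None of the lattices so obtained is contained in the multiple of the initial lattice by a uniformizer, since the trivial character is never removed. As $r_j$ is absolutely irreducible, the process stops. So we may assume that the trivial character is the only irreducible quotient of $W$.

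Suppose that $\dim W>1$. Then $W$ has a quotient $W'$ which is a non-split extension
$$
0\to W''\to W'\to1\to0,
$$
where $W''$ is $\epsilon$ or an irreducible summand of $V|_{G_K}$. The kernel of $W\to1$ has no crystalline period with $\varphi=1$. So the period given by Lemma \ref{lem-period}(2) has nonzero image in $D_\cris(1)$. Hence $D_\cris(W')\to D_\cris(1)$ is surjective, and $W'$ is crystalline. It is also unramified outside $3$. Thus it defines a nonzero class in $H^1_f(K,W'')$. But this group is zero, since $H^1_f(K,\Q_3(1))=0$ and $H^1_f(K,V)=0$.

Therefore $r_j$ has dimension one. By Lemma \ref{lem-period}(1), its fibre at $y_n$ is a character of $G_{K,3}$ which is crystalline with $\varphi$-eigenvalue of valuation $-t_n$. The sum of its two Hodge--Tate weights is then $2t_n$. It comes from an algebraic Hecke character of $K$, so its value on the Frobenius element of a prime above $7$ has complex absolute value $7^{-t_n}$. For $t_n>3$ this contradicts Lemma \ref{lem-gal}(1). Theorem \ref{th-conv} is proved. \qed

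\subsection{The main theorems and some consequences}\label{ssec-end}
Let $k$ be even. If $F$ is not a Saito--Kurokawa lift, Theorem \ref{th-sel} and \eqref{eq-split} give $H^1_f(K,V)=0$. So Theorem \ref{th-L} follows from Theorem \ref{th-conv}. By Theorem \ref{th-FM} we get $a(F,S_0)\neq0$.

Suppose that $F$ is the Saito--Kurokawa lift of an elliptic eigenform $f$ of weight $2k-2$. Then $a(F,S_0)$ is the third coefficient of the associated form of weight $k-\frac12$. By \cite{KZ}, it is nonzero if and only if the central value of $f\otimes\omega$ is nonzero. This holds by \cite[Theorem 2]{Jin}.

Since $a(F,S_0)$ is a Fourier coefficient of $\phi_1$, Theorem \ref{th-FJ} is proved. \qed

\medskip
Together with \cite[Theorem 2]{KS}, it shows that the convolution of Kohnen and Skoruppa represents the spinor $L$-function of every eigenform of even weight.

\begin{cor}
Let $F$ be a cuspidal eigenform of even weight $k$, with classically normalized spinor zeta function $Z_F(s)$. Let $\psi_m$ be the Fourier--Jacobi coefficients of the Maass lift of $\phi_1$. Then
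$$
Z_F(s)=\frac{\zeta(2s-2k+4)}{\langle\phi_1,\phi_1\rangle}\sum_{m\geq1}\frac{\langle\phi_m,\psi_m\rangle}{m^s}.
$$
\end{cor}

We also obtain the analogue of the duality between elliptic cusp forms and their Hecke algebra.

\begin{cor}
Let $k$ be even, and let $\mathbb{T}_k$ be the complex Hecke algebra of $S_k(\Sp_4(\Z))$. Then $(\mathsf{T},F)\mapsto a(\mathsf{T}F,S_0)$ is a perfect pairing between $\mathbb{T}_k$ and $S_k(\Sp_4(\Z))$.
\end{cor}

\begin{proof}
The algebra $\mathbb{T}_k$ is commutative and semisimple. By Theorem \ref{th-FJ}, the linear form $a(\cdot,S_0)$ is injective on each of its eigenspaces.
\end{proof}

\end{document}
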